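\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Graphs without large homogeneous sets\\ have many induced subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $i(G)$ be the number of pairwise non-isomorphic induced subgraphs of a graph $G$. We prove that if $G$ has $n$ vertices and no clique or independent set on more than $t$ vertices, then
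\[
 \log i(G)=\Omega\left(\frac nt\log\Big(2+\frac n{t^2}+\frac{t^2}n\Big)\right),
\]
and that this is best possible for all $n$ and $t\leq n$ for which such a graph exists. This determines the order of magnitude in a problem studied by Alon and Hajnal (1991), whose lower bound was $n/t^{O(\log t)}$. For $t=C\log n$ we obtain the Erd\H{o}s--R\'enyi conjecture, first proved by Shelah, with the optimal dependence on $C$.
\end{abstract}

\section{Introduction}

How few induced subgraphs can a graph have if it contains no large clique and no large independent set? For a graph $G$, let $i(G)$ denote the number of isomorphism types of induced subgraphs of $G$, including the graph with no vertices. A set of vertices is \emph{homogeneous} if it is a clique or an independent set, and $\hom(G)$ is the largest size of such a set. Every $n$-vertex graph satisfies $n+1\leq i(G)\leq 2^n$. Complete and edgeless graphs attain the lower bound, while a random graph has exponentially many induced subgraphs and only logarithmic homogeneous sets. All logarithms in this paper are binary.

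\paragraph{Ramsey graphs.}
An $n$-vertex graph $G$ is \emph{$C$-Ramsey} if $\hom(G)\leq C\log n$. Erd\H{o}s and R\'enyi conjectured that such graphs resemble random graphs in having $i(G)\geq 2^{cn}$, where $c>0$ depends only on $C$. As a step towards this conjecture, Alon and Hajnal~\cite{AH91} studied the relation between $i(G)$ and an arbitrary value of $t=\hom(G)$. They proved that
\begin{equation}\label{eq:AH}
 \log i(G)\geq \frac{n}{2t^{20\log(2t)}}.
\end{equation}
The conjecture itself was later proved by Shelah~\cite{She98}.

\paragraph{Larger homogeneous sets.}
The opposite end of the range is also understood. Alon and Bollob\'as~\cite{AB89}, and independently Erd\H{o}s and Hajnal~\cite{EH89}, showed that $i(G)=o(n^2)$ forces $\hom(G)=n-o(n)$. The latter paper also describes the graphs for which $i(G)$ is bounded by a fixed polynomial in $n$. These graphs have homogeneous sets of linear size.

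Much less is known in between. The bound~\eqref{eq:AH} is trivial as soon as $t\geq 2^{\sqrt{\log n}}$, and we know of no work determining the order of $\log i(G)$ for any $t$ with $\log n\ll t\ll n$. A related trade-off, between $\hom(G)$ and the number of distinct degrees in an induced subgraph, has been studied in~\cite{NT18,JKLY20,LP23}.

\paragraph{Main result.}
We solve the problem for every $t$, up to a constant factor in the exponent.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all positive integers $n$ and $t$, every $n$-vertex graph $G$ with $\hom(G)\leq t$ satisfies
\[
 \log i(G)\geq c\,\frac nt\log\Big(2+\frac n{t^2}+\frac{t^2}n\Big).
\]
\end{theorem}

\paragraph{Complementary constructions.}
Each term in this bound is necessary.

\begin{proposition}\label{pro:upper}
There is a constant $c'$ such that the following holds for all integers $1\leq t\leq n$. If some $n$-vertex graph has no homogeneous set of size greater than $t$, then there is such a graph $G$ with
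\[
 \log i(G)\leq c'\,\frac nt\log\Big(2+\frac n{t^2}+\frac{t^2}n\Big).
\]
\end{proposition}

Thus, for fixed $\delta>0$, the minimum of $\log i(G)$ has order $(n/t)\log n$ both when $t\leq n^{1/2-\delta}$ and when $t\geq n^{1/2+\delta}$. The logarithmic factor disappears at $t=\sqrt n$, where the extremal examples change.

\subsection{Applications and discussion}

\paragraph{A product inequality.}
Discarding the logarithmic factor in Theorem~\ref{thm:main} leaves a simple statement.

\begin{corollary}\label{cor:product}
Every $n$-vertex graph satisfies $\hom(G)\cdot\log i(G)=\Omega(n)$.
\end{corollary}

This is a graph counterpart of a theorem of Babai and Pyber~\cite{BP94}: a permutation group of degree $n$ with no alternating composition factor of degree greater than $t\geq4$ has $2^{\Omega(n/t)}$ orbits on subsets.

\paragraph{The Erd\H{o}s--R\'enyi conjecture.}
Taking $t=\lfloor C\log n\rfloor$ in Theorem~\ref{thm:main} and Proposition~\ref{pro:upper} gives the correct order of the constant in Shelah's theorem, and allows $C$ to grow with $n$.

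\begin{corollary}
Let $n$ be large and $2\leq C\leq n^{1/3}$. The minimum of $i(G)$ over all $n$-vertex $C$-Ramsey graphs is $2^{\Theta(n/C)}$, with absolute implicit constants.
\end{corollary}

\paragraph{Slowly growing hereditary classes.}
Suppose that $\log i(G)=O(n^\beta)$ for a fixed $\beta\in(0,1)$. Corollary~\ref{cor:product} gives $\hom(G)=\Omega(n^{1-\beta})$. If $\beta\neq1/2$, then either $\hom(G)\geq n^{1-\beta}\log n$, or the logarithmic factor in Theorem~\ref{thm:main} has order $\log n$ at $t=\hom(G)$. This gives the following.

\begin{corollary}
Let $\beta\in(0,1)$, and let $\mathcal C$ be a hereditary class with $2^{O(n^\beta)}$ unlabelled $n$-vertex graphs. Every $n$-vertex graph in $\mathcal C$ has a homogeneous set of size $\Omega(n^{1-\beta}\log n)$ if $\beta\neq1/2$, and of size $\Omega(\sqrt n)$ if $\beta=1/2$.
\end{corollary}

\paragraph{The leading constant.}
We have not optimised $c$. The following test case seems the most natural one.

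\begin{problem}
Does every graph $G$ with $t^2$ vertices and $\hom(G)\leq t$ satisfy $i(G)\geq 4^{(1-o(1))t}$? The disjoint union of $t$ cliques of size $t$ has $i(G)=\binom{2t}{t}$.
\end{problem}

\subsection{Proof strategy of the main result}

\paragraph{Basic approach.}
Fix a set $X$ of vertices, the \emph{core}, and partition the other vertices by their neighbourhoods in $X$. If $X$ is labelled, then choices made in different parts can be told apart, so their numbers multiply. Forgetting the labels costs a factor of about $n^{|X|}$. Counts of this kind are used in~\cite{AH91,She98}, and in the study of small classes in~\cite{BDSZ25}.

This is too wasteful for a sharp bound. In a disjoint union of $\sqrt n$ cliques of size $\sqrt n$, each labelled vertex identifies one clique, and the choices within that clique do not pay for the label.

\paragraph{Extension of the basic approach: profiles and defects.}
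Sylvester, Zamaraev, and Zhukovskii~\cite{SZZ26} recently overcame a similar logarithmic loss in proving that small classes have linear neighbourhood complexity. They count extensions of a large core whose symmetries are cheap to control. To find that core, they describe neighbourhoods by a \emph{profile} and a bounded \emph{defect}, and distinguish two cases according to the defects. Our key step, Lemma~\ref{lm:dichotomy}, adapts this idea to the unlabelled subgraphs of a single graph.

We divide a sparse graph into blocks, each dominated by one vertex, and use a core that contains random subsets of about half of the blocks. This core is large, but we label only one vertex per block. The random subsets are then fixed setwise, and their internal symmetries cost nothing. The profile of a vertex records the parity of its degree into each subset. If vertices in the same block usually differ on many other blocks, then there are enough profiles to pay for the labels. Otherwise, many neighbourhoods agree with a canonical one outside a bounded number of blocks. We can then delete all the defects and obtain many connected sets with no edges between them. The sizes of these sets can be read off without any labels. In contrast to~\cite{SZZ26}, we never pass to a minimal configuration, because we must keep a constant proportion of the graph.

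\paragraph{Recovering the last logarithm.}
These arguments prove Theorem~\ref{thm:main} without the term $n/t^2$, in a form that also takes into account any imbalance between cliques and independent sets (Theorem~\ref{thm:local}). To gain the missing term, we use an entropy increment, in the spirit of the regularity lemma, to find a partition in which most pairs of parts are nearly complete or nearly empty. We then run the Erd\H{o}s--Szekeres argument~\cite{ES35} on the parts, with unequal thresholds as in the work of Erd\H{o}s and Szemer\'edi~\cite{ESz72}. Each step contributes a whole homogeneous set rather than a single vertex.

\section{Preliminaries}

We write $\kappa(G):=\log i(G)$, and use $\omega(G)$, $\alpha(G)$, and $\Delta(G)$ for the clique number, independence number, and maximum degree. For $U\subseteq V(G)$, we abbreviate $\kappa(G[U])$ to $\kappa(U)$, and similarly for the other parameters. The parameter $\kappa$ is invariant under complementation and does not increase on passing to induced subgraphs. Two disjoint vertex sets are \emph{anticomplete} if there are no edges between them. Every $n$-vertex graph satisfies
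\begin{equation}\label{eq:basic}
 \kappa(G)\geq\log(n+1),\qquad n\leq(\Delta(G)+1)\alpha(G),\qquad n\leq4^{\hom(G)},
\end{equation}
where the last inequality is from~\cite{ES35}.

\subsection{Cores}

A set $X\subseteq V(G)$ \emph{separates} a family $\cP$ of disjoint vertex sets if any two vertices outside $X$ that belong to different members of $\cP$ have different neighbourhoods in $X$.

\begin{lemma}\label{lm:core}
If $G$ has $n$ vertices and $X$ separates $\cP$, then
\[
 \sum_{P\in\cP}\kappa(P)\leq\kappa(G)+|X|\log(2n).
\]
\end{lemma}

\begin{proof}
Choose $S_P\subseteq P$ for each $P\in\cP$, and let $S$ be the union of these sets. Decorate $G[X\cup S]$ by labelling the vertices of $X$ and recording which of them lie in $S$. The decorated graph determines each set $S_P$, since the part containing a vertex outside $X$ is determined by its neighbourhood in $X$. Hence there are at least $\prod_P i(G[P])$ non-isomorphic decorated graphs. Each unlabelled graph gives rise to at most $(2n)^{|X|}$ of them.
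\end{proof}

\subsection{Polarised sets}

For a vertex $v$ and a vertex set $U$, let
\[
 y(v,U):=\min\{|U\cap N(v)|,\ |U\setminus N(v)|\}.
\]
We call $U$ \emph{$D$-polarised} if $y(v,U)\leq D$ for all $v\in U$. This property passes to subsets. In a $D$-polarised set, at least half of the vertices attain the minimum in the same way. Together with~\eqref{eq:basic}, this gives the following.

\begin{lemma}\label{lm:polarised}
A $D$-polarised set $U$ has a subset $U'$ with $|U'|\geq|U|/2$ such that $G[U']$ or its complement has maximum degree at most $D$. In particular, $|U|\leq2(D+1)\hom(U)$.
\end{lemma}

\begin{lemma}\label{lm:split}
Let $G$ have $n$ vertices and let $0<D<n$. Then $V(G)$ has a partition $\cP$ into $D$-polarised sets of size greater than $D$ that is separated by a set $X$ with $|X|<|\cP|\leq n/D$.
\end{lemma}

\begin{proof}
Start with $\cP=\{V(G)\}$ and $X=\emptyset$. While some part $P$ contains a vertex $v$ with $y(v,P)>D$, add $v$ to $X$ and replace $P$ by $P\cap N(v)$ and $P\setminus N(v)$.
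\end{proof}

To find sparse sets of linear size, we will use Nikiforov's strengthening of a theorem of R\"odl~\cite{Rod86}. An \emph{embedding} of $H$ in $G$ is an isomorphism from $H$ onto an induced subgraph of $G$.

\begin{theorem}[\cite{Nik06}]\label{thm:nikiforov}
For every graph $H$ and every $\eta>0$ there is $\delta>0$ with the following property. If an $N$-vertex graph $G$ admits at most $(\delta N)^{|V(H)|}$ embeddings of $H$, then there is a set $S$ of at least $\delta N$ vertices such that $G[S]$ or its complement has at most $\eta\binom{|S|}{2}$ edges.
\end{theorem}

\subsection{Stars and block systems}

For $0<x\leq z$, define $E(x,z)=E(z,x):=x\log(1+z/x)$. The function $E$ is non-decreasing in each variable, and satisfies $E(x,z)\geq\min\{x,z\}$ and $E(\gamma x,\gamma z)=\gamma E(x,z)$ for $\gamma>0$. For all positive integers $x$ and $z$, in either order,
\begin{equation}\label{eq:E}
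 E(x,z)\leq x\log(1+z)\qquad\text{and}\qquad E(x,z)\leq\log\binom{x+z}{x}\leq3E(x,z).
\end{equation}
A \emph{star} is a vertex set with a \emph{centre}, that is, a member adjacent to all the other members. There may be further edges inside a star.

\begin{lemma}\label{lm:stars}
Let $m,s>0$. If $G$ contains at least $m$ pairwise anticomplete stars, each of size at least $s$, then $\kappa(G)\geq E(m,s)$.
\end{lemma}

\begin{proof}
We may round $m$ and $s$ up to integers. Each star has connected subsets of all sizes from $1$ to $s$. From each of $m$ stars take such a subset or the empty set. The component sizes of the resulting graph determine the multiset of chosen sizes, and there are $\binom{m+s}{m}$ such multisets.
\end{proof}

For positive integers $m$ and $s$, an \emph{$(m,s)$-system} is a graph $H$ with $\Delta(H)<2s$, together with a partition of $V(H)$ into stars $B_1,\dots,B_m$, called \emph{blocks}, such that
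\begin{itemize}
\item $s\leq|B_j|<2s$ for every $j$, and
\item the centre $v_j$ of $B_j$ has no neighbour in $B_{j+1}\cup\dots\cup B_m$.
\end{itemize}
The centres are pairwise non-adjacent. They also separate the blocks, because any other vertex belongs to the block of the first centre adjacent to it. A \emph{scale} is a number of the form $s=2^r$ with $r\geq0$ an integer.

\begin{lemma}\label{lm:greedy}
The vertex set of a graph $F$ can be partitioned into at most $\alpha(F)$ stars of size at most $\Delta(F)+1$ so that the following holds for every scale $s$. If the number $m_s$ of these stars with size in $[s,2s)$ is positive, then they are the blocks of an induced $(m_s,s)$-system.
\end{lemma}

\begin{proof}
Repeatedly choose a vertex of maximum degree in the remaining graph and remove its closed neighbourhood. The chosen vertices form an independent set, and none has a neighbour in a later star. When the first star with size in $[s,2s)$ is removed, the remaining graph has maximum degree less than $2s$ and contains all the stars of this scale.
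\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Most of the work goes into the following result. It lacks the term $n/t^2$, but it gives more when the clique number and the independence number are far apart.

\begin{theorem}\label{thm:local}
There is a constant $c_1\in(0,1]$ such that the following holds for all positive integers $n$ and $t\geq a$. If $G$ is an $n$-vertex graph with $\hom(G)\leq t$ and $\min\{\omega(G),\alpha(G)\}\leq a$, then
\[
 \kappa(G)\geq c_1\,\frac nt\log\Big(2+\frac{t^2}n+\frac ta\Big).
\]
\end{theorem}

We deduce Theorem~\ref{thm:main} from it in Section~\ref{sec:deduce}, and prove it in Section~\ref{sec:local}.

\subsection{Theorem~\ref{thm:main} follows from Theorem~\ref{thm:local}}\label{sec:deduce}

Put $M:=n/t^2$. If $M$ is bounded by a constant, then Theorem~\ref{thm:local} with $a=t$ is enough. We therefore assume that $M$, and hence $n$, is sufficiently large in terms of $c_1$. Set
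\[
 \varepsilon:=\frac{c_1}{256},\qquad D:=tM^{1/10},\qquad \lambda:=\frac{\log M}{16t}.
\]
It suffices to show that $\kappa(G)\geq\varepsilon(n/t)\log M$. Suppose that this is false.

\begin{claim}\label{cl:light}
There is a family $\cL$ of disjoint non-empty vertex sets, covering at least $n/2$ vertices, such that
\begin{itemize}
\item[(L1)] $\kappa(P)\leq c_1\lambda|P|/2$ for every $P\in\cL$;
\item[(L2)] $\sum_{P\in\cL}y(v,P)\leq D$ for every $v\in V(G)$.
\end{itemize}
\end{claim}

\begin{proof}
For a partition $\cP$ of $V(G)$, let $\Ent(\cP):=\sum_{P\in\cP}|P|\log(n/|P|)$. Splitting every part according to adjacency to a vertex $v$ increases $\Ent(\cP)$ by at least
\[
 g(v):=\sum_{P\in\cP}y(v,P)\log\frac{|P|}{y(v,P)},
\]
where terms with $y(v,P)=0$ are omitted. Let $Y:=(t/\varepsilon)\log(2n)$. Start with the trivial partition and $X=\emptyset$. While some $v$ has $g(v)\geq Y$, split by $v$ and add $v$ to $X$. At the end, $X$ separates $\cP$, we have $|X|\log(2n)\leq(\varepsilon/t)\Ent(\cP)$, and $g(v)<Y$ for all $v$.

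Theorem~\ref{thm:local} gives
\begin{equation}\label{eq:part}
 \kappa(P)\geq c_1\frac{|P|}{t}\log\frac{t^2}{|P|}\qquad\text{for every }P\in\cP.
\end{equation}
Writing $\Sigma:=\sum_P\kappa(P)$, we obtain $\Ent(\cP)\leq t\Sigma/c_1+n\log M$. By Lemma~\ref{lm:core},
\[
 \Sigma\leq\kappa(G)+\frac\varepsilon t\Ent(\cP)\leq2\varepsilon\frac nt\log M+\frac{\varepsilon}{c_1}\Sigma.
\]
Hence $\Sigma\leq4\varepsilon(n/t)\log M=c_1\lambda n/4$. The family $\cL$ of parts satisfying (L1) therefore covers at least $n/2$ vertices.

It remains to check (L2). Since $y(v,P)\leq|P|/2$, we have $\sum_Py(v,P)\leq g(v)<Y$. If $M\geq n^{1/10}$, then $Y\leq D$ and we are done. Suppose that $M<n^{1/10}$. By~\eqref{eq:part} and (L1), each $P\in\cL$ has size at least $t^2M^{-1/32}\geq n^{0.89}$, whereas $y(v,P)<Y\leq n^{0.6}$. Thus $\log(|P|/y(v,P))\geq\frac14\log(2n)$ whenever $y(v,P)>0$. It follows that $\sum_{P\in\cL}y(v,P)\leq4t/\varepsilon\leq D$.
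\end{proof}

\begin{claim}\label{cl:inside}
Let $P\in\cL$, and let $P'\subseteq P$ have size at least $|P|/2$. Put $t':=\hom(P')$ and $a':=\min\{\omega(P'),\alpha(P')\}$. Then
\[
 \log(2+t'/a')\leq\lambda t'\qquad\text{and}\qquad |P|\leq8DM^{1/16}a'.
\]
\end{claim}

\begin{proof}
By Theorem~\ref{thm:local} and (L1),
\[
 c_1\frac{|P'|}{t'}\log(2+t'/a')\leq\kappa(P')\leq\kappa(P)\leq c_1\lambda|P'|.
\]
This is the first inequality. As $t'\leq t$, it implies $t'\leq M^{1/16}a'$. By (L2), the set $P'$ is $D$-polarised, so Lemma~\ref{lm:polarised} gives $|P|\leq2|P'|\leq4(D+1)t'\leq8DM^{1/16}a'$.
\end{proof}

\paragraph{Errors between parts.}
Call a pair of distinct sets $P,R\in\cL$ \emph{dense} if the edge density $d$ between them is at least $1/2$, and \emph{sparse} otherwise. An \emph{error} is a non-edge across a dense pair or an edge across a sparse pair.

Choose $v,v'\in P$ and $w,w'\in R$ uniformly and independently. The pairs $vw$ and $v'w'$ differ in adjacency with probability $2d(1-d)\geq\min\{d,1-d\}$. If they differ, then either $vw$ and $vw'$ differ, or $vw'$ and $v'w'$ differ. Bounding the probabilities of these two events shows that the number of errors between $P$ and $R$ is at most
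\[
 2\sum_{v\in P}y(v,R)+2\sum_{w\in R}y(w,P).
\]
By (L2), there are at most $2nD$ errors in total. Call a vertex \emph{noisy} if it lies in more than $64D$ errors. At most $n/16$ vertices are noisy. Let $\cW_0$ consist of the sets in $\cL$ in which at most a quarter of the vertices are noisy. Writing $\|\cW\|$ for the number of vertices covered by a family $\cW$, we have $\|\cW_0\|\geq n/2-n/4=n/4$.

\paragraph{Building a clique and an independent set.}
We maintain a clique $Q^+$, an independent set $Q^-$, a family $\cW\subseteq\cW_0$, and a set $Z\supseteq Q^+\cup Q^-$ of discarded vertices. With $q:=|Q^+|+|Q^-|$, they satisfy the following conditions:
\begin{itemize}
\item[(I1)] every vertex that is covered by $\cW$ and lies outside $Z$ is adjacent to all of $Q^+$ and to none of $Q^-$;
\item[(I2)] $\|\cW\|\geq2^{-2\lambda q}\,n/4$;
\item[(I3)] $|Z|\leq72DM^{1/16}q$.
\end{itemize}
Initially $Q^+=Q^-=Z=\emptyset$ and $\cW=\cW_0$. We show that $q$ can always be increased. This is a contradiction, since $q\leq2t$.

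As $q\leq2t$, we have $\|\cW\|\geq M^{-1/4}n/4$ and $|Z|\leq144M^{-4/5}n$. Hence $\|\cW\|>4|Z|$, and some $P\in\cW$ has at most a quarter of its vertices in $Z$. Let $P'$ consist of the vertices of $P\setminus Z$ that are not noisy. Then $|P'|\geq|P|/2$, and we take $t'$ and $a'$ as in Claim~\ref{cl:inside}. Let $\cW^+$ consist of the members of $\cW\setminus\{P\}$ that form a dense pair with $P$, and let $\cW^-:=\cW\setminus\cW^+$.

Suppose that $\omega(P')=t'$ and $\alpha(P')=a'$. The other case is the same with the two signs exchanged. Put $x:=a'/(2t')\leq1/2$.
\begin{itemize}
\item If $\|\cW^+\|\geq x\|\cW\|$, add a largest clique of $P'$ to $Q^+$ and replace $\cW$ by $\cW^+$. Then $\log\|\cW\|$ decreases by at most $\log(2t'/a')\leq2\log(2+t'/a')\leq2\lambda t'$.
\item Otherwise, add a largest independent set of $P'$ to $Q^-$ and replace $\cW$ by $\cW^-$. Then $\log\|\cW\|$ decreases by at most $-\log(1-x)\leq2x=a'/t'\leq\lambda a'$, because $\lambda t'\geq1$.
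\end{itemize}
In both cases (I2) is preserved, and by (I1) the set $Q^+$ is still a clique and $Q^-$ is still independent. Finally, add to $Z$ the set $P$ and every vertex that forms an error with a newly added vertex. This restores (I1). If $b\geq a'$ vertices were added to $Q^+\cup Q^-$, then $|Z|$ grows by at most $8DM^{1/16}a'+64Db\leq72DM^{1/16}b$, so (I3) holds as well. This completes the deduction.

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We first analyse block systems, and use them to treat sparse graphs. We then reduce the general case to the sparse one.

\subsubsection{Profiles and defects}

\begin{lemma}\label{lm:dichotomy}
There is a constant $\gamma\in(0,1)$ with the following property. Let $H$ be an $(m,s)$-system with $s\geq2^{16}$ and $m\leq s^4$. Then at least one of the following holds:
\begin{itemize}
\item[(1)] $\kappa(H)\geq m\log s$;
\item[(2)] for at least $\gamma m$ indices $j$ there are sets $A_j\subseteq B_j$ with $v_j\in A_j$ and $|A_j|\geq\gamma s$, and these sets are pairwise anticomplete.
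\end{itemize}
\end{lemma}

\begin{proof}
Since $|V(H)|<2s^5$, we have
\begin{equation}\label{eq:label}
 \log(2|V(H)|)\leq6\log s.
\end{equation}
Put $\eta:=2^{-16}$ and $\ell:=40$, so that $(3/4)^\ell\leq\eta$. Let $C_j:=B_j\setminus\{v_j\}$, and note that $|C_j|\geq s/2$. For $u,u'\in C_j$, the \emph{defect} of $u$ relative to $u'$ is
\[
 \Def(u,u'):=\{i\neq j:\ N(u)\cap C_i\neq N(u')\cap C_i\}.
\]
Call $j$ \emph{tame} if there is $u_j\in C_j$ such that at least $\eta|C_j|$ vertices $u\in C_j$ satisfy $|\Def(u,u_j)|\leq\ell$. Otherwise call $j$ \emph{wild}.

\emph{Case 1: at least $m/2$ indices are wild.}
Choose a uniformly random set $J\subseteq[m]$ and, independently for each $i\in J$, a uniformly random set $R_i\subseteq C_i$. For $j\notin J$, the \emph{profile} of $u\in C_j$ is the vector $(|N(u)\cap R_i|\bmod2)_{i\in J}$. Partition $C_j$ into \emph{cells} according to profiles, and let $q_j$ be the proportion of pairs $(u,u')\in C_j^2$ that lie in a common cell.

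Fix a wild index $j$ and condition on $j\notin J$. Each $i\in\Def(u,u')$ distinguishes the profiles of $u$ and $u'$ with probability $1/4$, independently of the other indices. The profiles are thus equal with probability $(3/4)^{|\Def(u,u')|}$, and so $\mathbb Eq_j\leq\eta+(3/4)^\ell\leq2\eta$. By Markov's inequality, $q_j\leq4\eta$ with conditional probability at least $1/2$. We can therefore fix $J$ and the sets $R_i$ so that at least $m/8$ indices $j\notin J$ have $q_j\leq4\eta$. For each of these indices, every cell has size at most $2\sqrt\eta\,|C_j|=|C_j|/128$. By concavity of $\log(1+x)$,
\begin{equation}\label{eq:cells}
 \sum_{\text{cells }S\subseteq C_j}\log(1+|S|)\geq128\log\Big(1+\frac{|C_j|}{128}\Big)\geq128\log\frac s{256}\geq64\log s.
\end{equation}

Take as the core the set $\{v_1,\dots,v_m\}\cup\bigcup_{i\in J}R_i$, and extend it by any number of vertices from each cell. If the centres are labelled, then the induced graph determines the block of each of its vertices. It therefore determines the sets $R_i$, then all profiles, and then the number of vertices taken from each cell. An unlabelled graph has at most $|V(H)|^m$ such labellings. By~\eqref{eq:label} and~\eqref{eq:cells},
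\[
 \kappa(H)\geq\frac m8\cdot64\log s-6m\log s\geq m\log s.
\]

\emph{Case 2: the number $m'$ of tame indices is at least $m/2$.}
Let $\sigma:=\lceil\eta s/2\rceil$. For each tame $j$, fix a set $T_j$ of $\sigma$ vertices $u\in C_j$ with $|\Def(u,u_j)|\leq\ell$. Say that a tame index $i\neq j$ \emph{threatens} $u\in T_j$ if $i\in\Def(u,u_j)$, or if $u$ is adjacent to $u_i$ or to $v_i$. Since $\Delta(H)<2s$, the number of pairs $(i,u)$ such that $i$ threatens $u$ is at most
\[
 \ell\sigma m'+4sm'\leq\mu\sigma m',\qquad\text{where }\mu:=\ell+8/\eta.
\]
Select each tame index independently with probability $p:=1/(2\mu)$. A vertex $u\in T_j$ \emph{survives} if $j$ is selected and no selected index threatens $u$. The expected number of survivors is at least $p\sigma m'-p^2\mu\sigma m'=p\sigma m'/2$. Fix a selection with at least this many survivors. Then at least $pm'/4$ of the sets $T_j$ contain at least $p\sigma/4$ survivors each. For these $j$, let $A_j$ consist of $v_j$ and the survivors in $T_j$.

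Let $u\in T_j$ and $w\in T_i$ be survivors with $i\neq j$. Since $i$ does not threaten $u$, the vertex $u$ is not adjacent to $v_i$, and it has the same neighbours in $C_i$ as $u_j$. Since $j$ does not threaten $w$, the vertex $w$ is not adjacent to $u_j$. Hence $u$ and $w$ are non-adjacent. The centres are pairwise non-adjacent too, so (2) holds with $\gamma:=p\eta/8$.
\end{proof}

\begin{lemma}\label{lm:system}
There is a constant $c_2>0$ such that every $(m,s)$-system $H$ satisfies $\kappa(H)\geq c_2E(m,s)$.
\end{lemma}

\begin{proof}
If $s<2^{16}$, then $E(m,s)\leq s\log(1+m)\leq2^{16}\kappa(H)$ by~\eqref{eq:basic} and~\eqref{eq:E}. So let $s\geq2^{16}$.

If $m\leq s^4$, apply Lemma~\ref{lm:dichotomy}. Outcome (1) gives $\kappa(H)\geq E(m,s)/2$ by~\eqref{eq:E}. Outcome (2) gives $\kappa(H)\geq E(\gamma m,\gamma s)=\gamma E(m,s)$ by Lemma~\ref{lm:stars}.

Now let $m>s^4$. Each block has edges to fewer than $4s^2$ other blocks, so at least $m/(4s^2)\geq s$ blocks are pairwise anticomplete. By Lemma~\ref{lm:stars},
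\[
 \kappa(H)\geq s\log\frac m{4s^3}\geq s\log\frac{m^{1/4}}4\geq\frac s8\log m\geq\frac{E(m,s)}{16}.\qedhere
\]
\end{proof}

\subsubsection{Sparse graphs}

\begin{lemma}\label{lm:sparse}
There is a constant $c_3>0$ such that the following holds. If $F$ has $N\geq1$ vertices and $T\geq\max\{\Delta(F)+1,\alpha(F)\}$, then
\[
 \kappa(F)\geq c_3\,\frac NT\log\Big(2+\frac{T^2}N\Big).
\]
\end{lemma}

\begin{proof}
Put $x:=N/T$, $u:=T^2/N$, and $\theta:=1/100$. By~\eqref{eq:basic} we have $u\geq1$, and therefore
\[
 \log(2+u)\leq2\log(1+u)\qquad\text{and}\qquad\log(1+u)\leq4\log(1+u^{1/4})\leq4u^{1/4}.
\]
Apply Lemma~\ref{lm:greedy}, and consider the scales $s$ with $m_s>0$. They satisfy $s,m_s\leq T$ and $\sum_ssm_s>N/2$. By Lemma~\ref{lm:system}, it suffices to find a scale with $E(m_s,s)\geq\theta x\log(1+u)$. Suppose that there is none.

Fix a scale, and let $w:=\min\{m_s,s\}$ and $z:=\max\{m_s,s\}$. If $z\geq u^{1/4}w$, then $E(m_s,s)\geq\frac w4\log(1+u)$, so $w\leq4\theta x$. Otherwise,
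\[
 z\leq u^{1/4}E(m_s,s)\leq4\theta x\sqrt u=4\theta\sqrt N.
\]
Thus every scale satisfies $s\leq4\theta x$, or $m_s\leq4\theta x$, or $\max\{m_s,s\}\leq4\theta\sqrt N$. Summing a geometric series for each of the three possibilities gives
\[
 \sum_ssm_s\leq8\theta xT+8\theta xT+32\theta^2N<N/2,
\]
a contradiction.
\end{proof}

\subsubsection{Polynomially many induced subgraphs}

The next lemma is a consequence of the work of Erd\H{o}s and Hajnal~\cite{EH89}. We include a short proof.

\begin{lemma}\label{lm:poly}
For every $L\geq1$ there is $K(L)\geq1$ such that every graph $G$ with $N\geq1$ vertices and $N\geq K(L)\hom(G)$ satisfies $\kappa(G)\geq L\log N$.
\end{lemma}

\begin{proof}
Choose $d$ with $2^d-d\geq L+1$. Let $H$ be the bipartite graph with a part $X_0$ of size $d$ and a second part containing one vertex with each of the $2^d$ possible neighbourhoods. Let $h:=d+2^d$ and $\eta:=c_3/(10L)$, and take $\delta$ from Theorem~\ref{thm:nikiforov}. We choose $K(L)$ sufficiently large in terms of these constants. Then $N\geq K(L)$ is large as well.

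Suppose that there are more than $(\delta N)^h$ embeddings of $H$. Then some embedding of $X_0$ has at least $\delta^hN^{2^d}$ extensions. Each of the $2^d$ neighbourhoods in its image is thus realised by at least $\delta^hN$ vertices. By Lemma~\ref{lm:core} and~\eqref{eq:basic},
\[
 \kappa(G)\geq2^d\log(\delta^hN)-d\log(2N)\geq L\log N.
\]

Otherwise, after complementing if necessary, some set $S$ with $|S|\geq\delta N$ spans at most $\eta\binom{|S|}2$ edges. At least half of its vertices have at most $2\eta|S|$ neighbours in $S$. They induce a graph $F$ with $N'\geq\delta N/2$ vertices and $\Delta(F)\leq4\eta N'$. As $K(L)$ is large, Lemma~\ref{lm:sparse} applies with $T:=5\eta N'$. It gives $\kappa(F)\geq2L\log(25\eta^2N')\geq L\log N$.
\end{proof}

\begin{lemma}\label{lm:homogeneous}
There are constants $s_1$ and $\beta>0$ such that the following holds. If $H$ is an $(m,s)$-system with $s\geq s_1$, $m\leq s^4$, and $\kappa(H)<m\log s$, then $\omega(H)\geq\beta s$ or $\alpha(H)\geq\beta ms$.
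\end{lemma}

\begin{proof}
Let $s_1:=\max\{2^{16},\gamma^{-2}\}$, and take the sets $A_j$ from outcome (2) of Lemma~\ref{lm:dichotomy}. They are separated by the $m$ centres, so Lemma~\ref{lm:core} and~\eqref{eq:label} give $\sum_j\kappa(A_j)\leq7m\log s$. Since $|A_j|\geq\gamma s\geq\sqrt s$, at least $\gamma m/2$ of the sets satisfy
\[
 \kappa(A_j)\leq\frac{14}\gamma\log s<\frac{30}\gamma\log|A_j|.
\]
By Lemma~\ref{lm:poly}, each of these contains a homogeneous set of size at least $\gamma s/K(30/\gamma)$. Either one of the homogeneous sets is a clique, or their union is independent. We may thus take $\beta:=\gamma^2/(2K(30/\gamma))$.
\end{proof}

\subsubsection{Reduction to sparse graphs}

Fix integers $t\geq a\geq1$. Call a graph \emph{admissible} if it satisfies $\hom\leq t$ and $\min\{\omega,\alpha\}\leq a$. Admissibility is preserved by taking induced subgraphs and complements. Let
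\[
 \Psi(n):=\frac nt\log\Big(2+\frac{t^2}n+\frac ta\Big),\qquad K:=K(12).
\]
All constants below are independent of $n$, $t$, and $a$. The ratio $\Psi(n)/n$ is non-increasing and is at least $1/t$. Moreover,
\begin{equation}\label{eq:Psi}
 \Psi(n)\leq\frac{3n}t\log(1+t)\leq3\max\{1,n/t\}\log(1+n),
\end{equation}
where for $n\leq t$ we used concavity. By~\eqref{eq:basic}, the theorem therefore holds whenever $n/t$ is bounded. In particular, it holds whenever $t$ is bounded, since $n\leq4^t$.

\begin{claim}\label{cl:sparse}
There is a constant $c_4>0$ such that every admissible graph $F$ with $N\geq1$ vertices and $\Delta(F)\leq Kt$ satisfies $\kappa(F)\geq c_4\Psi(N)$.
\end{claim}

\begin{proof}
Put $T:=2Kt$ and $u:=t/a$, and let $u_0$ be sufficiently large in terms of $K$, $\beta$, and $s_1$. Lemma~\ref{lm:sparse} gives
\[
 \kappa(F)\geq\frac{c_3}{2K}\cdot\frac Nt\log\Big(2+\frac{t^2}N\Big).
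\]
This suffices if $u\leq u_0$ or $u\leq(t^2/N)^{10}$. We may thus assume that $t\geq u>u_0$ and $N>t^2u^{-1/10}$. Then $\alpha(F)\geq N/T>au^{9/10}/(2K)>a$, and admissibility forces $\omega(F)\leq a$.

Apply Lemma~\ref{lm:greedy}. There are at most $t$ stars, so those of size less than $N/(2t)$ cover at most $N/2$ vertices. Hence $\sum2sm_s\geq N/2$, where the sum is over the scales with $N/(4t)<s\leq T$. These scales add up to less than $2T$, so one of them has $m:=m_s\geq N/(8T)$. For this scale,
\[
 s>\frac{tu^{-1/10}}4\geq\frac{t^{9/10}}4.
\]
Since $t\geq u>u_0$, we have $s\geq s_1$ and $m\leq t\leq s^4$. We also have
\[
 \beta s>\frac{\beta au^{9/10}}4>a\geq\omega(F)
 \qquad\text{and}\qquad
 \beta ms\geq\frac{\beta N^2}{64Kt^2}\geq\frac{\beta t^{9/5}}{64K}>t\geq\alpha(F).
\]
Lemma~\ref{lm:homogeneous}, applied to this $(m,s)$-system, now gives
\[
 \kappa(F)\geq m\log s\geq\frac N{32Kt}\log(1+t).
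\]
The claim follows from~\eqref{eq:Psi}.
\end{proof}

Let $G$ be an admissible graph with $n$ vertices.

\paragraph{The case $n\leq t^5$.}
We may assume that $t\geq2$ and $n>Kt$. Apply Lemma~\ref{lm:split} with $D=Kt$ to obtain $\cP$ and $X$. Every $P\in\cP$ has size greater than $K\hom(P)$, so Lemma~\ref{lm:poly} gives
\[
 \kappa(P)\geq12\log|P|\geq12\log t\geq2\log(2n).
\]
Since $|X|<|\cP|$, Lemma~\ref{lm:core} yields $\kappa(G)\geq\frac12\sum_P\kappa(P)$. By Lemma~\ref{lm:polarised}, Claim~\ref{cl:sparse}, and the monotonicity of $\Psi(n)/n$, each part satisfies $\kappa(P)\geq c_4(|P|/2)\Psi(n)/n$. Hence $\kappa(G)\geq c_4\Psi(n)/4$. We conclude that there is a constant $c_5>0$ such that $\kappa(G)\geq c_5\Psi(n)$ whenever $n\leq t^5$.

\paragraph{The case $n>t^5$.}
We may assume that $t$ is sufficiently large in terms of $c_5$. Apply Lemma~\ref{lm:split} with $D:=t\log^2n$. By~\eqref{eq:basic} we have $D\leq4t^3<n$. Lemma~\ref{lm:polarised} shows that every part has size at most $2(D+1)t\leq t^5$, so the previous case applies to it. By Lemma~\ref{lm:core},
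\[
 \kappa(G)\geq c_5\sum_{P\in\cP}\Psi(|P|)-\frac nD\log(2n)\geq c_5\Psi(n)-\frac{2n}{t\log n}\geq\frac{c_5}2\Psi(n).
\]
This proves Theorem~\ref{thm:local}, and with it Theorem~\ref{thm:main}.\qed

\section{Graphs with few induced subgraphs}

For large $t$ the extremal examples are disjoint unions of cliques. For small $t$ we substitute such unions into a Ramsey graph.

\begin{proof}[Proof of Proposition~\ref{pro:upper}]
It suffices to construct a graph with at least $n$ vertices, since deleting vertices increases neither $\hom$ nor $\kappa$.

Suppose first that $t^2\geq n$. Let $r:=\lceil n/t\rceil$, so that $r\leq\min\{t,2n/t\}$, and let $G$ be the disjoint union of $r$ cliques of size $t$. Then $\hom(G)\leq t$ and $i(G)=\binom{r+t}r$. By~\eqref{eq:E},
\[
 \kappa(G)\leq3E(r,t)\leq3E(2n/t,2t)=\frac{6n}t\log\Big(1+\frac{t^2}n\Big).
\]

Now suppose that $M:=n/t^2>1$, and put $h:=\lceil4\log M\rceil+60$. As $h=O(\log(2+M))$, it is enough to achieve $\kappa(G)\leq8hn/t$. If $t<h$, then any $n$-vertex graph with $\hom(G)\leq t$ will do, because $\kappa(G)\leq n$.

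Otherwise, let $q:=\lfloor t/h\rfloor\geq t/(2h)$ and $m:=\lceil n/q^2\rceil\leq2n/q^2$. Then $m\leq8h^2M\leq2^{h/2}$, since both $8h^2$ and $M$ are at most $2^{h/4}$. By the theorem of Erd\H{o}s~\cite{Erd47}, there is an $m$-vertex graph $R$ with $\hom(R)\leq h$. Replace each vertex of $R$ by a disjoint union of $q$ cliques of size $q$, and join two of these copies completely whenever the corresponding vertices of $R$ are adjacent. The resulting graph $G$ has $mq^2\geq n$ vertices and satisfies $\hom(G)\leq hq\leq t$.

An induced subgraph of $G$ is determined up to isomorphism by the isomorphism types of its intersections with the $m$ copies. Each copy has $\binom{2q}q\leq4^q$ such types. Hence $\kappa(G)\leq2qm\leq4n/q\leq8hn/t$.
\end{proof}

\end{document}
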